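\documentclass[aps,onecolumn,groupedaddress]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newenvironment{pf}{\par\noindent{\it Proof.} }{\hfill$\square$\par\medskip}

\begin{document}

\title{First order transition of Potts models on all two-dimensional hyperbolic lattices proved by the random-cluster method}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ferromagnetic $q$-state Potts models are studied on periodic lattices in the hyperbolic plane, deep inside a large system with fixed boundary spins. We prove that the spontaneous magnetization and the internal energy jump at the transition temperature, for every such lattice and every $q\ge3$. This includes the 3-state clock model on the pentagonal lattice, and establishes a conjecture made on numerical grounds by Gendiar, Krcmar, Ueda and Nishino. The discontinuity holds in the random-cluster model for all real $q>2$. This threshold cannot be lowered, since the Ising transition on the regular tessellations is continuous. The proof shows that, if the transition were continuous, the magnetizations induced by adjacent parts of the boundary would be strictly superadditive, which is incompatible with criticality.
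\end{abstract}

\maketitle

\section{Introduction}

The order of the transition of the ferromagnetic $q$-state Potts model~\cite{Wu} depends on the lattice. On the square lattice it is continuous for $q\le4$~\cite{DST} and of the first order for $q>4$~\cite{DGHMT}. In mean-field theory the dividing value is $q=2$~\cite{BGJ}. The mean-field answer for $q=3$ has been proved on hypercubic lattices of sufficiently high dimension~\cite{BC}.

Gendiar {\it et al.} studied $N$-state clock models on the pentagonal lattice by the corner transfer matrix renormalization group method~\cite{Gendiar}. For $N=3$, which is the 3-state Potts model, they found jumps of the magnetization and of the bond energy at the center of a large system with fixed boundary spins. They conjectured that the transition is of the first order for all $q\ge3$ on all hyperbolic lattices. Later tensor network calculations agree with this~\cite{Mosko}.

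Rigorous results have been more limited. On regular trees, where a recursion relation is available, the transition is discontinuous for $q>2$~\cite{CCST,Haggstrom}. On hyperbolic tessellations and other nonamenable graphs, results of the first order type have been obtained when $q$ is large~\cite{Jonasson,HJL,Schonmann}. H\"aggstr\"om {\it et al.} showed that a jump of the magnetization is equivalent to a jump of the bond energy, and left open when it occurs~\cite{HJL}. Hutchcroft proved that there is no jump for $q=2$ on unimodular transitive nonamenable graphs, and recorded the expectation that there is one for all $q>2$~\cite{Hutchcroft}. We know of no earlier proof for $q=3$ on the pentagonal lattice.

In this paper we prove that the transition is discontinuous for every real $q>2$ on every periodic lattice in the hyperbolic plane. Neither $q$ nor the coordination number has to be large, and no numerical input is used.

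Section~II defines the lattices and the models, and explains the method. Section~III contains the theorem and its proof, first for the magnetization and then for the internal energy. Section~IV states the conclusions.

\section{Potts models on hyperbolic lattices}

We use the upper half-plane with the metric $|dz|/\im z$, and call $\im z$ the height of $z$. Distances are hyperbolic, except for $|z-z'|$ and for lengths of real intervals. The functions $\log\im z$ and $\log|z-x|$, with $x$ real, are 1-Lipschitz. Points at distance $d$ satisfy $|z-z'|\le(e^d-1)\im z$. We write $D(x,s)=\{z:|z-x|\le s\}$.

A {\it hyperbolic lattice} is a connected graph $G$ whose bonds are geodesic segments, with two properties. Every bounded set meets finitely many sites and bonds, and $G$ is invariant under a discrete group $\Gamma$ of isometries with compact quotient. All regular and Archimedean tessellations of the hyperbolic plane are of this kind. Bonds are allowed to cross, so that further neighbors may be coupled as well.

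By compactness there is $\ell\ge1$ such that every bond has length at most $\ell$ and every point is within $\ell$ of a site. Also, a set of bounded diameter meets a bounded number of sites and bonds, and sites at bounded distance are joined by a path with a bounded number of bonds. The group $\Gamma$ is nonamenable and fixes no point of the circle at infinity.

The Potts Hamiltonian is
\begin{equation}
{\cal H}=-\sum_{\langle uv\rangle}\delta(\sigma_u,\sigma_v),\qquad \sigma_v\in\{1,\dots,q\},
\end{equation}
and we set $k_{\rm B}=1$. The 3-state clock model is the case $q=3$, up to an affine change of the energy. We fix the boundary spins to $1$ and send the boundary to infinity.

In the random-cluster representation~\cite{Grimmett}, each bond of a finite graph is open or closed. A configuration has the weight
\begin{equation}
p^{\#\rm open}(1-p)^{\#\rm closed}\,q^{\#\rm clusters},\qquad p=1-e^{-1/T},
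\end{equation}
which makes sense for real $q\ge1$. To {\it wire} a set of sites means to identify them when clusters are counted. The notation $S\lr S'$ always means that a path of open bonds joins $S$ to $S'$, without the help of any wiring. For a finite set $F$ of bonds, $\phi^1_F$ is the measure on $F$ in which all sites having a bond outside $F$ are wired together. The infinite-volume free and wired measures are $\phi^0$ and $\phi^1$, and both are $\Gamma$-invariant. For integer $q\ge2$ the magnetization and the energy of a bond $e=\langle uv\rangle$ are
\begin{equation}
{\cal M}_v=\frac{q\langle\delta(\sigma_v,1)\rangle-1}{q-1}=\phi^1(v\lr\infty),\qquad
{\cal E}_e=-\langle\delta(\sigma_u,\sigma_v)\rangle=-\frac{\phi^1(e\text{ open})}{p}.
\label{ES}
\end{equation}
The internal energy per bond ${\cal E}$ is the average of ${\cal E}_e$ over the finitely many $\Gamma$-orbits of bonds. We put
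\[
\theta(p)=\max_v\phi^1_p(v\lr\infty),\qquad p_c=\inf\{p:\theta(p)>0\}.
\]
Comparison with independent percolation~\cite{BS,Grimmett} gives $0<p_c<1$. The corresponding temperature is $T_0$.

We use the following standard facts for $q\ge1$~\cite{Grimmett,HJL}.
\begin{itemize}
\item[(a)] Increasing events are positively correlated, and so are decreasing events (FKG).
\item[(b)] The measures increase stochastically with $p$ and with additional wiring. Given the states of some bonds, the others follow a random-cluster measure with the induced wiring. In particular, the conditional law on $F$ is dominated by $\phi^1_F$, provided that every originally wired site has a bond outside $F$.
\item[(c)] Given all other bonds, a bond is open with probability between $p/[p+q(1-p)]$ and $p$. With (a), this allows the endpoint of a connection to be moved a bounded distance at the cost of a constant factor. We call this {\it gluing}.
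\item[(d)] As the system grows, the free measures increase to $\phi^0$ and the wired measures decrease to $\phi^1$. The functions $\theta(p)$ and $\phi^1_p(A)$, for local increasing $A$, are right-continuous. If $\theta(p)=0$, then $\phi^0_p=\phi^1_p$.
\end{itemize}

Our finite system $\Lambda$ is the subgraph spanned by the sites with $\im z\ge\eta$ and $|z|\le1/\eta$. Its boundary $\partial\Lambda$ consists of its sites with a neighbor outside $\Lambda$. For $W\subset\partial\Lambda$, let $\phi^W$ be the measure on $\Lambda$ with $W$ wired, and write $\phi^\partial$ when $W=\partial\Lambda$. As $\eta\to0$, $\phi^\emptyset\to\phi^0$ and $\phi^\partial\to\phi^1$. For a closed interval $J=[x-s,x+s]$ we put
\[
W_J=\{v\in\partial\Lambda:\ \re v\in J,\ \im v<e^\ell\eta\}.
\]
We denote by $z(x,s)$ a site within $\ell$ of $x+is$, and write $z_J=z(x,s)$.

The method is to fix only the spins in $W_J$ and to observe the magnetization at a site $o$,
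\begin{equation}
m(J)=\phi^{W_J}(o\lr W_J).
\end{equation}
Suppose that the transition is continuous, so that $\theta$ is small just above $p_c$. Joining two neighboring intervals then produces a relative gain of order $(q-2)\theta$ in $m$, while the losses are of order $\theta^2\log(1/\theta)$. Hence $\sum_Im(I)$ over a partition of $[-1,1]$ can be made arbitrarily small by refining the partition. On the other hand, criticality bounds this sum from below.

The auxiliary estimates adapt known techniques. Lalley used embedded branching processes for percolation in the hyperbolic plane~\cite{Lalley}. Decoupling by a blocking event is familiar from the flat lattice~\cite{Alexander,DST}. The iterations in Lemmas~\ref{upper} and \ref{twosided} follow the pattern of Kesten's arm separation~\cite{Kesten} and of Ancona's inequalities~\cite{Ancona,GL}. Lemma~\ref{critical} is a criterion of the Simon--Lieb type~\cite{Simon}.

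\section{Rigorous results}

\begin{theorem}
On every hyperbolic lattice and for every real $q>2$, we have $\theta(p_c)>0$. For every integer $q\ge3$, the magnetization ${\cal M}_v$ at each site vanishes for $T>T_0$ and is positive at $T=T_0$, and the latent heat per bond ${\cal E}(T_0+0)-{\cal E}(T_0)$ is positive.
\end{theorem}

In Secs.~III\,A--III\,C we assume that
\begin{equation}
\theta(p_c)=0,
\label{assume}
\end{equation}
and derive a contradiction. The letters $c$ and $C$ denote positive constants that depend only on $G$ and $q$, and may change from line to line. Finite-volume statements hold for all sufficiently small $\eta$. How small may depend on $p$ and on the finitely many intervals and annuli involved.

\subsection{Decoupling across half-annuli}

Let $F(x,s)$ be the set of bonds of $\Lambda$ with both ends in $\{s<|z-x|<\lambda s\}$, where $\lambda$ is fixed in Lemma~\ref{block}. A {\it crossing} of $F(x,s)$ is an open path in it from $\{|z-x|\le e^\ell s\}$ to $\{|z-x|\ge e^{-\ell}\lambda s\}$. Every open path from $D(x,s)$ to $\{|z-x|\ge\lambda s\}$ contains a crossing.

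\begin{lemma}\label{block}
There are $p_1\in(p_c,1)$, an integer $\lambda>4e^{2\ell}$ and $c_0>0$ such that, for all $p\le p_1$ and all $x,s,W$,
\[
\phi^W\bigl(F(x,s)\text{ has no crossing}\bigm|\text{the bonds outside }F(x,s)\bigr)\ge c_0 .
\]
\end{lemma}

\begin{pf}
By (b) it suffices to consider $\phi^1_F$ with $F=F(x,s)$. We construct a curve that no crossing can meet.

{\it Constants.} Take a Euclidean segment from height $h$ to height $h/M$, with $M\ge3$ and horizontal displacement at most $h/2$. Each piece of it has length at most $\sqrt2$ times the change of $\log\im z$ along that piece. Hence at most $\kappa\log M$ sites lie within $\ell$ of it, where $\kappa$ depends only on $G$. Choose $\varepsilon_0>0$ with $(1-\varepsilon_0)^\kappa\ge e^{-1/2}$.

Let $B(v)$ be the set of bonds with both ends within $R+\ell$ of $v$. Call $v$ {\it bad} if an open path joins it to a site at distance at least $R$. This event depends only on $B(v)$. By Eq.~(\ref{assume}) and (d), we can choose $R$ so that $\phi^1_{B(v)}(v\text{ bad})<\varepsilon_0$ at $p_c$ for all $v$. There are finitely many orbits of sites, so the inequality persists up to some $p_1>p_c$. Set
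\[
R'=2R+5\ell,\qquad K=e^{R'},\qquad n=\lfloor M/6K\rfloor ,
\]
where $M>6K$ is chosen below. Fix an integer $\lambda>4e^{2R+2\ell}$.

{\it Trees of cells.} Put $\rho=\sqrt\lambda\,s$. Two {\it roots} are the points of height $\rho/4K$ on the semicircle $|z-x|=\rho$. Starting from them we build two finite trees. A node $w=a+ih$ is {\it terminal} if $h<Me^\ell\eta$. Otherwise it has the $n$ children
\[
w'=a+3jKh/M+ih/M,\qquad j=0,\dots,n-1 .
\]
The cell $Q(w)$ consists of the bonds of $F$ with midpoint in the box
\[
|\re z-a|\le Kh,\qquad h/M<\im z\le h .
\]
For a terminal node we drop the lower bound on $\im z$, and its cell still has a bounded number of bonds. The horizontal ranges of the children are disjoint and lie inside that of the parent, so the cells of a tree are disjoint. All boxes lie in $\{\rho/2\le|z-x|\le3\rho/2\}$. Thus a nonterminal cell contains every bond of $G$ with midpoint in its box.

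A nonterminal node $w$ {\it accepts} its child $w'$ if
\begin{itemize}
\item[(i)] all bonds of $Q(w)$ with midpoint within $R'$ of $w$ or $w'$ are closed, and
\item[(ii)] no site $v$ within $\ell$ of the Euclidean segment $[w,w']$, and with $B(v)\subset Q(w)$, is bad.
\end{itemize}
By (a)--(c), this has $\phi^1_{Q(w)}$-probability at least $c_R(1-\varepsilon_0)^{\kappa\log M}\ge c_RM^{-1/2}$, with $c_R>0$ independent of $M$. Fix $M$ so large that $nc_RM^{-1/2}\ge2$.

A terminal node {\it survives} if all bonds of its cell are closed. Any other node survives if it accepts a surviving child. Survival is a decreasing event, so by (b) we may bound its probability from below using the product of the measures $\phi^1_{Q(w)}$. Choose a constant $\sigma\in(0,n^{-2}]$ below the survival probability of every terminal node. Suppose that each child of $w$ survives with probability at least $\sigma$, and let $Z\le n$ be the number of accepted children. Then $w$ survives with probability at least
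\[
{\rm E}[1-(1-\sigma)^Z]\ge2\sigma-\sigma^2n^2/2\ge\sigma .
\]
By induction, each root survives with probability at least $\sigma$.

{\it The barrier.} Require that both roots survive. Require also that the bonds of $F$ which meet the arc between the roots, or have their midpoint within $R'$ of a root, are closed. The number of these bonds is bounded, so by (a) and (c) the whole event has probability at least some $c_0>0$. Follow a line of accepted surviving nodes from each root to a terminal node, and continue vertically to the real axis. Together with the arc, this gives a curve in $\{\rho/2\le|z-x|\le3\rho/2\}$ which joins the real axis on the two sides of $x$.

A crossing would have an open bond $e$ meeting this curve at some point $y$. Both ends of $e$ would be bad, since the ends of the crossing are more than $2R$ apart. The point $y$ is not on the arc. If $y$ is within $R'-\ell$ of a node of the curve, the midpoint of $e$ lies in the box of that node, in the box of its parent, or above a root. In each case $e$ is closed. If $y$ is elsewhere on a final vertical segment, then $e$ belongs to a terminal cell and is closed. In the remaining case $y$ lies on a segment $[w,w']$, more than $2(R+2\ell)$ from both ends. The ball of radius $R+2\ell$ about $y$ is then inside the box of $w$. Hence an end $v$ of $e$ has $B(v)\subset Q(w)$, contrary to (ii).
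\end{pf}

From now on $p\in(p_c,p_1]$, so that $\theta=\theta(p)>0$.

\begin{lemma}\label{mix}
Let $X$ and $Y$ be the sets $D(x,s)$ and $\{|z-x|\ge\lambda s\}$, in either order. Let $A$ be an increasing event depending on the bonds with both ends in $X$, and let $B$ be any event depending on the bonds with both ends in $Y$. Then
\[
\phi^W(A\cap B)\le c_0^{-1}\,\phi^{W\setminus Y}(A)\,\phi^W(B).
\]
\end{lemma}

\begin{pf}
Let ${\cal C}$ be the set of sites that lie in $Y$ or are joined to $Y$ by open paths. Lemma~\ref{block} gives $c_0\phi^W(A\cap B)\le\phi^W(A\cap B\cap\{{\cal C}\cap X=\emptyset\})$. Reveal ${\cal C}$ and all bonds touching it, which determines $B$. The revealed part is attached to the rest only through the single wired set. The remaining bonds therefore follow the measure on $\Lambda\setminus{\cal C}$ with $W\setminus{\cal C}$ wired. This is also their law under $\phi^{W\setminus Y}$, given that all bonds touching ${\cal C}$ are closed. So when ${\cal C}\cap X=\emptyset$, the conditional probability of $A$ is at most $\phi^{W\setminus Y}(A)$.
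\end{pf}

For $\beta>0$, call a crossing of $F(x,s)$ {\it low} if all its sites have height at most $\beta s$. Any other crossing visits one of a bounded number of sites at bounded distance from $x+is$, with bounds depending on $\beta$.

\begin{lemma}\label{low}
For every $\varepsilon>0$ there is $\beta>0$, independent of $p,x,s,W$, such that $F(x,s)$ has a low crossing with $\phi^W$-probability at most $\varepsilon$.
\end{lemma}

\begin{pf}
Let $\beta\le1/(2\lambda)$ and $t=2e^\ell\beta s$. Along a low crossing, $|\re z-x|$ goes from at most $e^\ell s$ to at least $3e^\ell s$, in steps of at most $e^\ell\beta s$. The crossing therefore enters $D(y,t)$ for every $y$ in $[x+2e^\ell s,x+3e^\ell s]$, or for every $y$ in the mirror image of this interval about $x$. It starts in $\{|z-y|\ge\lambda t\}$, so it crosses $F(y,t)$. Each of the two intervals contains $k=\lfloor1/(6\lambda\beta)\rfloor$ points $y$ whose sets $F(y,t)$ are disjoint. By Lemma~\ref{block} the probability is at most $2(1-c_0)^k$.
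\end{pf}

\subsection{Magnetization induced by a part of the boundary}

We first show that every interval acts on its own scale with strength comparable to $\theta$. For $J=[x-s,x+s]$ and $h\le s$, let $A_h(J)$ be the event that an open path joins $\{\re z\in J,\ \im z\le h\}$ to $\{|z-x|\ge2s\}$. It increases with $h$ and depends only on bonds in $D(x,\lambda s)$. Let $A(J)=A_{e^\ell\eta}(J)$.

\begin{lemma}\label{upper}
For every interval $J$,
\[
u(J):=\lim_{h\to0}\limsup_{\eta\to0}\phi^\partial(A_h(J))\le C\theta .
\]
In particular $\phi^\partial(A(J))\le C\theta$ for small $\eta$.
\end{lemma}

\begin{pf}
Let $\bar u=\sup_Ju(J)\le1$. Divide $J$ into $\lambda^3$ intervals $J'$, with centers $x'$ and half-length $s'=s/\lambda^3$. For small $h$, a path realizing $A_h(J)$ starts above some $J'$ and reaches $\{|z-x'|\ge\lambda^3s'\}$. It thus realizes $A_h(J')$ and crosses $F(x',\lambda^2s')$.

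By Lemmas~\ref{mix} and \ref{low}, the case of a low crossing has probability at most $c_0^{-1}\varepsilon\,\phi^\partial(A_h(J'))$. Otherwise one of at most $C_\beta$ fixed sites is joined to height $h$ or less. For each of these sites, the probability of this is at most $\theta$ in the limit $\eta\to0$ followed by $h\to0$. Hence
\[
\bar u\le\lambda^3\bigl(c_0^{-1}\varepsilon\,\bar u+C_\beta\theta\bigr).
\]
Take $\varepsilon=c_0/(2\lambda^3)$. The last assertion follows because $\theta>0$.
\end{pf}

\begin{lemma}\label{lower}
For every interval $J$, $\ \phi^{W_J}(z_J\lr W_J)\ge c\theta$.
\end{lemma}

\begin{pf}
We first claim that for every interval $I=[x-s,x+s]$ there is a site $v$, at bounded distance from $x+is$, whose cluster accumulates at an interior point of $I$ with $\phi^1$-probability at least $\theta/2$.

Since $\Gamma$ fixes no point at infinity, the circle at infinity is covered by finitely many open arcs $U_j$ with $\gamma_jU_j\cap U_j=\emptyset$ for some $\gamma_j\in\Gamma$. There is $\alpha>0$ such that every arc subtending an angle less than $\alpha$ at the point $i$ lies in some $U_j$. Among fixed representatives of the orbits, choose $v_0$ with $\phi^1(v_0\lr\infty)=\theta$. An infinite cluster accumulates at a point outside $U_j$ or at a point outside $\gamma_jU_j$. By invariance, one of the sites $v_0$ and $\gamma_j^{-1}v_0$ has a cluster that accumulates outside $U_j$ with probability at least $\theta/2$. Call this site $v_j$.

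Choose $\gamma\in\Gamma$ with $\gamma(i)$ within the diameter of the quotient from $x+i\zeta s$. If $\zeta$ is a sufficiently small constant, the complement of the interior of $I$ subtends an angle less than $\alpha$ at $\gamma(i)$. It then lies in some $\gamma U_j$, and $v=\gamma v_j$ proves the claim.

Next put $t=\lambda^{k+1}s$. Suppose that the cluster of $v$ accumulates at an interior point of $I$ and leaves $D(x,t)$. Then for every $h$, an open path joins $\{\re z\in I,\ \im z\le h\}$ to $\{|z-x|\ge t\}$. In $\Lambda$ such a path realizes $A_h(I)$ and crosses $F(x,\lambda^js)$ for $j=1,\dots,k$. By Lemma~\ref{block}, its $\phi^\partial$-probability is at most $(1-c_0)^k\phi^\partial(A_h(I))$. The existence of the path is an increasing union of local events, so the upper bound passes to $\phi^1$. By Lemma~\ref{upper}, the situation supposed has probability at most $(1-c_0)^kC\theta$. Fix $k$ so that this is at most $\theta/4$.

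Thus, with $\phi^1$-probability at least $\theta/4$, the cluster of $v$ is infinite and contained in $D(x,t)$. Let $E$ be the event that an open path in $\Lambda\cap D(x,t)$ joins $v$ to $\partial\Lambda$. By (d), $\phi^\partial(E)\ge\theta/4$. Lemma~\ref{mix}, with $Y=\{|z-x|\ge\lambda t\}$ and $B$ the sure event, gives $\phi^{\partial\Lambda\setminus Y}(E)\ge c_0\theta/4$.

Given $J$, choose $I$ so that $J=[x-\lambda t,x+\lambda t]$. For small $\eta$ we have $\partial\Lambda\setminus Y\subset W_J$. Hence $\phi^{W_J}(v\lr W_J)\ge c_0\theta/4$, and gluing replaces $v$ by $z_J$.
\end{pf}

We now fix the observation site $o=z(0,\lambda^4)$, whose height exceeds $\lambda^3$. For $J=[x-s,x+s]\subset[-1,1]$, define
\[
D_J=D(x,\lambda^3s),\qquad \tau(J)=\phi^0(o\lr z_J).
\]
The event $o\lr W_J$ implies both $A(J)$ and $o\lr D_J$. The latter depends only on bonds in $\{|z-x|\ge\lambda^2s\}$. Lemmas~\ref{mix} and \ref{upper} therefore give, for every $W\subset\partial\Lambda$,
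\begin{equation}
\phi^W(o\lr W_J)\le C\theta\,\phi^{W\setminus D(x,\lambda s)}(o\lr D_J).
\label{split}
\end{equation}

\begin{lemma}\label{twosided}
For every $J\subset[-1,1]$,
\[
\phi^0(o\lr D_J)\le C\tau(J),\qquad c\,\theta\,\tau(J)\le m(J)\le C\theta\,\tau(J).
\]
\end{lemma}

\begin{pf}
For $0<t\le\lambda^3$ put $f(t)=\phi^0(o\lr D(x,t))$ and $g(t)=\phi^0(o\lr z(x,t))$. For $t\le1$, gluing gives $g(\lambda^3t)\le C_1g(t)$. A path from $o$ to $D(x,t)$ reaches $D(x,\lambda^3t)$ and crosses $F(x,t)$. We treat a low crossing by Lemmas~\ref{mix} and \ref{low}, and any other crossing by gluing. Doing this under $\phi^\emptyset$ and letting $\eta\to0$, we obtain
\[
f(t)\le c_0^{-1}\varepsilon f(\lambda^3t)+C_\beta\,g(t),\qquad t\le1 .
\]
With $\varepsilon=c_0/(2C_1)$ this yields
\[
\frac{f(t)}{g(t)}\le C_\beta+\frac12\,\frac{f(\lambda^3t)}{g(\lambda^3t)} .
\]
For $1<t\le\lambda^3$ the ratio is bounded, since $g(t)\ge c$. By iteration it is bounded for all $t$. Thus $\phi^0(o\lr D_J)=f(\lambda^3s)\le CC_1g(s)$, which is the first inequality.

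The upper bound on $m(J)$ now follows from Eq.~(\ref{split}) with $W=W_J$, because $W_J\subset D(x,\lambda s)$ and $\phi^\emptyset$ is dominated by $\phi^0$. For the lower bound, (a) and (b) give
\[
m(J)\ge\phi^\emptyset(o\lr z_J)\,\phi^{W_J}(z_J\lr W_J).
\]
The first factor tends to $\tau(J)>0$, and the second is at least $c\theta$ by Lemma~\ref{lower}.
\end{pf}

\begin{lemma}\label{critical}
For every finite family of intervals $I\subset[-1,1]$ covering $[-1,1]$,
\[
\sum_Im(I)\ge c\theta .
\]
The constant does not depend on the family.
\end{lemma}

\begin{pf}
Take any $p'\in(p_c,p_1]$. Lemma~\ref{lower}, gluing and Eq.~(\ref{split}), all at the parameter $p'$, give
\[
c\,\theta(p')\le\sum_I\phi^\partial_{p'}(o\lr W_I)\le C\theta(p')\sum_I\phi^\partial_{p'}(o\lr D_I).
\]
We cancel $\theta(p')>0$. Let $E_{I,L}$ be the local increasing event that $o$ is joined to $D_I$ or to a site at distance at least $L$ from $o$. Letting $\eta\to0$, we get $\sum_I\phi^1_{p'}(E_{I,L})\ge c$. Now let $p'\downarrow p_c$, and then $L\to\infty$. By (d) and Eq.~(\ref{assume}),
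\[
c\le\sum_I\phi^1_{p_c}(o\lr D_I)=\sum_I\phi^0_{p_c}(o\lr D_I)\le\sum_I\phi^0_p(o\lr D_I).
\]
By Lemma~\ref{twosided}, each term on the right is at most $C\tau(I)$, and hence at most $Cm(I)/\theta$.
\end{pf}

\subsection{Jump of the magnetization}

So far we have used only $q\ge1$ and Eq.~(\ref{assume}). The condition $q>2$ enters in the next lemma.

\begin{lemma}\label{super}
Let $J=[a,b]\subset[-1,1]$. Let $J_1=[a,t]$ and $J_2=[t+\delta|J|,b]$ both have length at least $|J|/3$, where $\delta>0$. If $q>2$, then
\[
m(J_1)+m(J_2)\le\bigl[1-c\,(q-2)\,\theta+C\theta^2\log(1/\delta)\bigr]\,m(J).
\]
\end{lemma}

\begin{pf}
Write $W_k=W_{J_k}$. Let $P$ be the measure on $\Lambda$ in which $W_1$ and $W_2$ are each wired, but are not wired to each other. Write $\sim$ for belonging to the same cluster when these wirings are counted. Put
\[
P_2=P(W_1\sim W_2),\qquad P_3=P(o\sim W_1\sim W_2).
\]
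Wiring $W_1$ to $W_2$ removes one cluster unless they are already joined. Up to normalization, it therefore multiplies the weight by $q$ on $\{W_1\sim W_2\}$ and leaves it unchanged elsewhere. The probability that $o$ is joined to exactly one of the two sets is $P(o\sim W_1)+P(o\sim W_2)-2P_3$. We obtain the identity
\begin{equation}
\phi^{W_1\cup W_2}(o\lr W_1\cup W_2)
=\frac{P(o\sim W_1)+P(o\sim W_2)+(q-2)P_3}{1+(q-1)P_2}.
\label{merge}
\end{equation}
By (b), the left side is at most $m(J)$, and $P(o\sim W_k)\ge m(J_k)$. Hence
\begin{equation}
m(J_1)+m(J_2)\le[1+(q-1)P_2]\,m(J)-(q-2)P_3 .
\label{merge2}
\end{equation}

The sites $z_{J_1}$ and $z_{J_2}$ are at bounded distance from $z_J$. By (a), (b), gluing and Lemmas~\ref{lower} and \ref{twosided},
\begin{equation}
P_3\ge\phi^\emptyset(o\lr z_J)\prod_{k=1,2}\phi^{W_k}(z_J\lr W_k)\ge c\,\tau(J)\,\theta^2\ge c\,\theta\,m(J).
\label{P3}
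\end{equation}

To bound $P_2$, note that $P_2\le\phi^\partial(W_1\lr W_2)$. For $0\le j\le\log_2(1/\delta)$, put $d_j=2^{-j}|J|$ and divide $[t-d_j,t+d_j]$ into $8\lambda^2$ intervals of half-length $s_j=d_j/(8\lambda^2)$. Any $y\in J_1$ and $y'\in J_2$ satisfy $d_j/2<y'-y\le d_j$ for one such $j$. They then lie in two intervals $I,I'$ of the $j$-th division, whose centers are at least $(4\lambda^2-2)s_j$ apart. There are at most $C\log(1/\delta)$ such pairs of intervals in all. For each pair, $W_I\lr W_{I'}$ implies $A(I)\cap A(I')$. If $x$ is the center of $I$, these two events depend on bonds in $D(x,\lambda s_j)$ and in $\{|z-x|\ge\lambda^2s_j\}$, respectively. Lemmas~\ref{mix} and \ref{upper} bound the probability of their intersection by $C\theta^2$. Therefore
\begin{equation}
P_2\le C\theta^2\log(1/\delta).
\label{P2}
\end{equation}
Substituting Eqs.~(\ref{P3}) and (\ref{P2}) into Eq.~(\ref{merge2}) proves the lemma.
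\end{pf}

It remains to fill the gap between $J_1$ and $J_2$. Let $\nu=\lceil\theta^{-2}\rceil$. For $J=[a,b]$ consider the cut points
\[
t_j=a+\Bigl(\frac13+\frac j{3\nu}\Bigr)|J|,\qquad j=0,\dots,\nu .
\]
By (b), the numbers $m([t_j,b])$ decrease with $j$ and lie between $0$ and $m(J)$. So some $j<\nu$ satisfies
\[
m([t_j,b])-m([t_{j+1},b])\le m(J)/\nu\le\theta^2m(J).
\]
Apply Lemma~\ref{super} to $[a,t_j]$ and $[t_{j+1},b]$, with $\delta=1/(3\nu)$. This gives
\[
m([a,t_j])+m([t_j,b])\le\bigl[1-c\,(q-2)\,\theta+C\theta^2\log(3\nu)\bigr]\,m(J).
\]
The constants do not depend on $p$. By Eq.~(\ref{assume}) and (d), $\theta(p)\to0$ as $p\downarrow p_c$, and so $\theta\log(3\nu)\to0$. We can therefore fix $p>p_c$ and $r\in(0,1)$ such that every $J\subset[-1,1]$ has a cut point with
\begin{equation}
m([a,t_j])+m([t_j,b])\le r\,m(J).
\label{contract}
\end{equation}

Starting from $[-1,1]$, cut every interval in this way for $n$ generations. The chosen cuts may depend on $\eta$. However, all intervals that can appear belong to a finite family determined by $n$ and $\nu$, so one sufficiently small $\eta$ serves for every estimate. We obtain $2^n$ intervals $I$ covering $[-1,1]$. Lemma~\ref{critical} and Eq.~(\ref{contract}) give
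\[
c\,\theta(p)\le\sum_Im(I)\le r^n .
\]
The left side is positive and independent of $n$, so this is false for large $n$. Thus Eq.~(\ref{assume}) cannot hold, and $\theta(p_c)>0$.

By gluing, $\phi^1_{p_c}(v\lr\infty)>0$ for every site $v$. This probability vanishes for $p<p_c$ by definition. Equation~(\ref{ES}) then gives the jump of the magnetization.

\subsection{Jump of the internal energy}

We use Theorem~3.1 of Ref.~\cite{HJL}. For a quasi-transitive nonamenable unimodular graph and $q\ge1$, it states that $\phi^1_{p_c}$ has no infinite cluster if and only if $p\mapsto\phi^1_p(e\text{ open})$ is left-continuous at $p_c$ for every bond $e$. A hyperbolic lattice meets these hypotheses, because the nonamenable group $\Gamma$ acts on it with finitely many orbits and finite stabilizers.

Since $\theta(p_c)>0$, the function $\phi^1_p(e\text{ open})$ jumps at $p_c$ for some $e$. It is nondecreasing in $p$ for every $e$, so the jumps of different orbits cannot cancel. By Eq.~(\ref{ES}), ${\cal E}(T_0+0)>{\cal E}(T_0)$. This completes the proof of Theorem~1.

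\section{Conclusions}

We have proved that the $q$-state Potts model with fixed boundary spins has a first order transition deep inside every periodic lattice in the hyperbolic plane, for all $q\ge3$. This confirms the observation of Ref.~\cite{Gendiar} for the 3-state clock model on the pentagonal lattice, and the general conjecture stated there. Together with the continuity theorem for $q=2$~\cite{Hutchcroft}, it settles the order of the transition for all Potts models on the regular hyperbolic tessellations: the transition is discontinuous exactly when $q\ge3$.

The value $q=2$ is singled out by the coefficient of $P_3$ in Eq.~(\ref{merge}), which plays the role of the cubic term in Landau theory. That identity holds on any graph. The hyperbolic geometry is needed to show that the gain it provides is of order $\theta$, while the competing term is of order $\theta^2$ up to a logarithm.

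Since the proof is by contradiction, it gives no value for $T_0$ or for the size of the jumps. It does not address the critical exponents of the clock models with $N\ge4$. The barrier in Lemma~\ref{block} and the count leading to Eq.~(\ref{P2}) rely on the boundary at infinity being one-dimensional. The corresponding statement for higher-dimensional hyperbolic lattices, and for general nonamenable graphs, is not proved here.

\begin{thebibliography}{99}
\bibitem{Wu} F.~Y.~Wu, Rev. Mod. Phys. {\bf 54}, 235 (1982).
\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion, Commun. Math. Phys. {\bf 349}, 47 (2017).
\bibitem{DGHMT} H.~Duminil-Copin, M.~Gagnebin, M.~Harel, I.~Manolescu, and V.~Tassion, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54}, 1363 (2021).
\bibitem{BGJ} B.~Bollob\'as, G.~Grimmett, and S.~Janson, Probab. Theory Relat. Fields {\bf 104}, 283 (1996).
\bibitem{BC} M.~Biskup and L.~Chayes, Commun. Math. Phys. {\bf 238}, 53 (2003).
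\bibitem{Gendiar} A.~Gendiar, R.~Krcmar, K.~Ueda, and T.~Nishino, Phys. Rev. E {\bf 77}, 041123 (2008).
\bibitem{Mosko} M.~Mosko {\it et al.}, {\it Vertex representation of hyperbolic tensor networks}, arXiv:2406.03426.
\bibitem{CCST} J.~T.~Chayes, L.~Chayes, J.~P.~Sethna, and D.~J.~Thouless, Commun. Math. Phys. {\bf 106}, 41 (1986).
\bibitem{Haggstrom} O.~H\"aggstr\"om, Probab. Theory Relat. Fields {\bf 104}, 231 (1996).
\bibitem{Jonasson} J.~Jonasson, Stoch. Proc. Appl. {\bf 79}, 335 (1999).
\bibitem{HJL} O.~H\"aggstr\"om, J.~Jonasson, and R.~Lyons, Ann. Probab. {\bf 30}, 443 (2002); arXiv:math/0008191.
\bibitem{Schonmann} R.~H.~Schonmann, Commun. Math. Phys. {\bf 219}, 271 (2001).
\bibitem{Hutchcroft} T.~Hutchcroft, Commun. Math. Phys. {\bf 404}, 227 (2023); arXiv:2007.15625.
\bibitem{Grimmett} G.~Grimmett, {\it The Random-Cluster Model} (Springer, Berlin, 2006).
\bibitem{BS} I.~Benjamini and O.~Schramm, Electron. Commun. Probab. {\bf 1}, 71 (1996).
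\bibitem{Lalley} S.~P.~Lalley, Ann. Inst. H. Poincar\'e Probab. Stat. {\bf 34}, 151 (1998).
\bibitem{Alexander} K.~S.~Alexander, Probab. Theory Relat. Fields {\bf 110}, 441 (1998).
\bibitem{Kesten} H.~Kesten, Commun. Math. Phys. {\bf 109}, 109 (1987).
\bibitem{Ancona} A.~Ancona, Ann. Math. {\bf 125}, 495 (1987).
\bibitem{GL} S.~Gou\"ezel and S.~P.~Lalley, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46}, 129 (2013).
\bibitem{Simon} B.~Simon, Commun. Math. Phys. {\bf 77}, 111 (1980); E.~H.~Lieb, {\it ibid.} {\bf 77}, 127 (1980).
\end{thebibliography}

\end{document}
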